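\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Lmin}{\underline{\Lambda}}
\newcommand{\eps}{\varepsilon}

\title{An elementary convergence proof for implicit approximations of the supercooled Stefan problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cuchiero, Reisinger and Rigger proved that an implicit time-stepping scheme and a Donsker-type scheme converge to the minimal solution of the supercooled Stefan problem, through blow-ups. We give short, self-contained proofs of both theorems. For the Donsker scheme, the strong approximation of random walks is replaced by one inequality that passes to weak limits. An integration by parts and optional stopping show that only the minimal solution satisfies it. The argument needs no initial density, no exponential moments and no perturbation of the initial condition. It also shows that physical solutions are unique for every initial law.
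\end{abstract}

\section{Introduction}

In one space dimension, the supercooled Stefan problem asks for a function $u$ and a freezing front $\Lambda$ such that
\begin{equation}\label{eq:pde}
\partial_t u=\tfrac12\partial_{xx}u\ \text{ for }x>\Lambda_t,\qquad
u(t,\Lambda_t)=0,\qquad
\dot\Lambda_t=\tfrac{\alpha}{2}\partial_xu(t,\Lambda_t).
\end{equation}
Here $\alpha>0$, the temperature of the liquid is $-u$, and $u(0,\cdot)$ is a probability density on $[0,\infty)$. The speed of the front can blow up in finite time \cite{Sherman}. A formulation that allows the front to jump (see \cite{DNS}) is
\begin{equation}\label{eq:mv}
W_t=X_{0-}+B_t,\qquad
\tau=\inf\{t\ge0:W_t\le\Lambda_t\},\qquad
\Lambda_t=\alpha\P(\tau\le t),
\end{equation}
where $B$ is a Brownian motion independent of the initial position $X_{0-}$. This equation may have several solutions. The smallest one, $\Lmin$, is called \emph{minimal} \cite{CRS}. A solution whose jumps are as small as possible, in the sense of \eqref{eq:physical} below, is called \emph{physical}.

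Convergence of an explicit time-stepping scheme through blow-ups was established in \cite{KRSS}. Cuchiero, Reisinger and Rigger \cite{CRR} treated an implicit version with more general noise, and then a Donsker scheme in which $B$ is replaced by a random walk with time step $h$. Their main result, \cite[Theorem 3.12]{CRR}, says that the minimal solution of the Donsker scheme converges to $\Lmin$ at all continuity points. It assumes that $X_{0-}$ has a bounded density, that the steps have an exponential moment, and that the walk starts from
\begin{equation}\label{eq:perturbed}
X^h_{0-}=\big(\lfloor X_{0-}/\sqrt h\rfloor+\lfloor\log(h)^2\rfloor\big)\sqrt h .
\end{equation}
The proof uses a rate of Koml\'os--Major--Tusn\'ady type in the Prokhorov metric, a Lipschitz mapping theorem for that metric, a family of penalised optimisation problems, and results from \cite{CRS} on the Skorokhod $M_1$-topology. The shift in \eqref{eq:perturbed} is there to absorb the coupling error.

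Our proof uses none of these tools. It has three parts.
\begin{enumerate}[(i)]
\item Hitting times converge pathwise, so limit points of the scheme solve \eqref{eq:mv}.
\item Minimality on the grid gives $\alpha\P(W_{\tau\wedge t}\le x)\ge x$ for $x<\Lambda_t$. This inequality passes to weak limits.
\item The only solution of \eqref{eq:mv} satisfying this inequality is $\Lmin$.
\end{enumerate}
The outside input is limited to textbook facts: the theorems of Helly and Donsker, Skorokhod's representation, and basic properties of Brownian motion. No error has to be estimated, so the three hypotheses above disappear (Theorem \ref{thm:donsker}). In particular, the shift can be omitted, as conjectured in \cite[Remark 3.14]{CRR}. Part (i) also gives the time-stepping theorem \cite[Theorem 2.9]{CRR} in a few lines, without its assumptions on nested grids and atoms.

Several ingredients come from earlier work. Tarski's argument \cite{Tarski} was applied to minimal solutions in \cite[Theorem 4.1]{LS}. Part (i) is a pathwise form of the crossing arguments in \cite{DIRT} and \cite[Proposition 2.1]{CRS}. The plan of showing that limit points are physical and then proving uniqueness goes back to \cite{DIRT}. Part (iii) combines Kato's inequality \cite{Kato} with conservation of the mean, which was used in \cite{HLS} to prove blow-up.

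The result closest to (iii) is due to Blore and Hambly \cite{BH}. They compare a physical solution with the minimal one through exponential martingales, and obtain uniqueness for bounded densities when $\Lmin$ is continuous on some interval $(0,\eps)$. Other uniqueness results under conditions on the data appear in \cite{DNS,MS,Munoz}, and Baker \cite{Baker} showed that uniqueness is equivalent to stability of $\Lmin$ under perturbation of the data. We know of no earlier proof for arbitrary initial laws. The recent preprint \cite{Q} extends an error bound of \cite{CRR} to the blow-up regime. Only an excerpt of it was available to us, so we cannot exclude some overlap.

Section \ref{sec:time} contains part (i) and the time-stepping theorem. Section \ref{sec:donsker} contains parts (ii) and (iii) and the main theorem. It ends with two complements that the main proof does not use: uniqueness of physical solutions, and the convergence rate of \cite{CRR} for weak feedback.

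\subsection{Notation}

Let $M$ be the set of nondecreasing right-continuous functions $\ell\colon[0,\infty)\to[0,\alpha]$, with the convention $\ell_{0-}=0$. We write $\ell^n\to\ell$ in $M$ if $\ell^n_t\to\ell_t$ at every continuity point $t$ of $\ell$. By Helly's theorem, every sequence in $M$ has a convergent subsequence.

For a c\`adl\`ag process $W$ and $\ell\in M$, put
\[
\tau(W,\ell)=\inf\{t\ge0:W_t\le\ell_t\},\qquad
\Gamma_W[\ell]_t=\alpha\P(\tau(W,\ell)\le t).
\]
By right-continuity, the infimum is attained when it is finite. The map $\Gamma_W\colon M\to M$ preserves the pointwise order. We call $\ell$ a \emph{solution for $W$} if $\Gamma_W[\ell]=\ell$, and a \emph{supersolution} if $\Gamma_W[\ell]\le\ell$. Finally, $[t]_h=\lfloor t/h\rfloor h$, and an \emph{$h$-step function} is a function $w$ with $w_t=w_{[t]_h}$ for all $t$.

\section{Convergence of the time-stepping scheme}\label{sec:time}

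One construction gives the minimal solutions of the equation and of both schemes.

\begin{lemma}\label{lem:tarski}
For any c\`adl\`ag process $W$, the pointwise infimum $\Lambda$ of all supersolutions is a solution, and hence the minimal one. If the paths of $W$ are $h$-step functions, then $\Lambda$ is an $h$-step function.
\end{lemma}

\begin{proof}
The constant $\alpha$ is a supersolution, and $M$ is closed under pointwise infima. For every supersolution $\ell$ we have $\Gamma_W[\Lambda]\le\Gamma_W[\ell]\le\ell$, so $\Gamma_W[\Lambda]\le\Lambda$. Applying $\Gamma_W$ again shows that $\Gamma_W[\Lambda]$ is a supersolution, so $\Gamma_W[\Lambda]\ge\Lambda$.

For the last claim, let $\ell_t=\Lambda_{[t]_h}\le\Lambda_t$. Then $\tau(W,\ell)$ is a grid point or infinite, so $\Gamma_W[\ell]_t=\Gamma_W[\ell]_{[t]_h}\le\Lambda_{[t]_h}=\ell_t$. Thus $\ell$ is a supersolution, and $\ell=\Lambda$.
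\end{proof}

By the last claim, it makes no difference to the minimal solution of a scheme whether the boundary is read only at grid points, as in the operators of \cite{CRR}.

In the rest of this section, $W=X_{0-}+Z$, where $X_{0-}$ is any real random variable and $Z$ is a continuous process with $Z_0=0$, independent of $X_{0-}$. As in \cite{CRR}, we assume the \emph{crossing property}
\begin{equation}\label{eq:crossing}
\P\Big(\tau<\infty,\ \inf_{0\le s\le\eta}(Z_{\tau+s}-Z_\tau)=0\Big)=0,\qquad\eta>0,
\end{equation}
for all stopping times $\tau$ of the natural filtration of $W$. Brownian motion satisfies it by the strong Markov property. Let $\Lmin$ be the minimal solution for $W$. The \emph{implicit time-stepping scheme} is the minimal solution $\Lmin^\Delta$ for $W^\Delta_t=W_{[t]_\Delta}$.

\begin{theorem}\label{thm:time}
We have $\Lmin^\Delta\le\Lmin$ for all $\Delta>0$, and $\Lmin^\Delta\to\Lmin$ in $M$ as $\Delta\to0$.
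\end{theorem}

The proof rests on the following lemma, which also serves for the Donsker scheme.

\begin{lemma}\label{lem:limit}
Let $W^n\to W$ locally uniformly, almost surely. Let $\Lambda^n$ be a solution for $W^n$, and suppose that $\Lambda^n\to\Lambda$ in $M$. Then $\tau^n:=\tau(W^n,\Lambda^n)$ converges almost surely to $\tau:=\tau(W,\Lambda)$ in $[0,\infty]$, and $\Lambda$ is a solution for $W$.
\end{lemma}

\begin{proof}
Suppose that $\tau^n\to s<\infty$ along a subsequence. For every continuity point $t>s$ of $\Lambda$,
\[
W_s=\lim W^n_{\tau^n}\le\lim\Lambda^n_t=\Lambda_t .
\]
Letting $t\downarrow s$ gives $W_s\le\Lambda_s$. Hence $\tau\le\liminf\tau^n$.

Since $W-\Lambda$ is lower semicontinuous and right-continuous, $\tau$ is a stopping time of the natural filtration. By \eqref{eq:crossing}, almost surely on $\{\tau<\infty\}$ there are times $t>\tau$, arbitrarily close to $\tau$, with $W_t<W_\tau\le\Lambda_t$. As $W$ is continuous, they can be chosen to be continuity points of $\Lambda$. Then $W^n_t<\Lambda^n_t$ for large $n$, and so $\limsup\tau^n\le\tau$.

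It follows that $\Lambda_t=\lim\alpha\P(\tau^n\le t)=\alpha\P(\tau\le t)$ for all but countably many $t$. By right-continuity, this holds for all $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:time}]
Put $\ell_t=\Lmin_{[t]_\Delta}$. If $\tau(W^\Delta,\ell)\le t$, then $\tau(W,\Lmin)\le[t]_\Delta$. Thus $\ell$ is a supersolution for $W^\Delta$, and $\Lmin^\Delta\le\ell\le\Lmin$ by Lemma \ref{lem:tarski}. By Lemma \ref{lem:limit}, every limit point as $\Delta\to0$ is a solution for $W$. It lies below $\Lmin$, so it equals $\Lmin$.
\end{proof}

\section{A Donsker-type approximation}\label{sec:donsker}

From now on $W=X_{0-}+B$, with an arbitrary real random variable $X_{0-}$ independent of the Brownian motion $B$. Let $(Y_k)_{k\ge0}$ be i.i.d.\ with mean $0$ and variance $1$, and let $X^h_{0-}$ be independent of $(Y_k)$. The \emph{Donsker scheme} is the minimal solution $\Lmin^h$ for
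\[
W^h=X^h_{0-}+B^h,\qquad B^h_t=\sqrt h\sum_{k=0}^{\lfloor t/h\rfloor}Y_k .
\]
The sum starts at $k=0$ to match \cite{CRR}. Starting at $k=1$ changes nothing below.

\subsection{Convergence results}

For a solution $\Lambda$ with hitting time $\tau$, consider the condition
\begin{equation}\label{eq:key}
\alpha\P(W_{\tau\wedge t}\le x)\ge x\qquad\text{for all }x<\Lambda_t .
\end{equation}
It says that the front passes a level $x$ only if the mass frozen at or below $x$ is enough to carry it there. To verify it, we use the time $s(x)=\inf\{r\ge0:\Lambda_r>x\}$ at which the front passes $x$. If $x<\Lambda_t$, then $s(x)\le t$ and
\begin{equation}\label{eq:inclusion}
\{\tau<s(x)\}\cup\{W_{s(x)}\le x\}\subseteq\{W_{\tau\wedge t}\le x\}.
\end{equation}
Indeed, if $\tau<s(x)$, then $W_\tau\le\Lambda_\tau\le x$. If $\tau\ge s(x)$ and $W_{s(x)}\le x$, then $\tau=s(x)$, because $x\le\Lambda_{s(x)}$. This argument applies to any c\`adl\`ag process in place of $W$.

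\begin{lemma}\label{lem:discrete}
The pair $(W^h,\Lmin^h)$ satisfies \eqref{eq:key} for every $t\ge0$.
\end{lemma}

\begin{proof}
Write $\Lambda=\Lmin^h$ and $\tau=\tau(W^h,\Lambda)$. We may assume $0\le x<\Lambda_t$. As $\Lambda$ is an $h$-step function, $s=s(x)$ is a grid point and $\Lambda_s>x$. Let $\ell\in M$ equal $\Lambda$ on $[0,s)$, $x$ on $[s,s+h)$, and $\alpha$ afterwards. Since $\ell_s<\Lambda_s$, it is not a supersolution. The inequality $\Gamma_{W^h}[\ell]\le\ell$ can fail only on $[s,s+h)$, and its failure there means that
\[
\alpha\P(\tau<s\text{ or }W^h_s\le x)>x .
\]
Now apply \eqref{eq:inclusion}.
\end{proof}

The heart of the proof is that \eqref{eq:key} singles out the minimal solution.

\begin{proposition}\label{prop:unique}
Let $\Lambda$ be a solution for $W$ that satisfies \eqref{eq:key} at each of its continuity points $t>0$. Then $\Lambda=\Lmin$.
\end{proposition}

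\begin{proof}
Write $\ell=\Lmin\le\Lambda$ and $\sigma=\tau(W,\ell)\ge\tau=\tau(W,\Lambda)$. Set
\[
g(t,x)=\alpha\P(W_{\sigma\wedge t}\le x)-x,\qquad
G(t,x)=\alpha\P(W_{\tau\wedge t}\le x)-x .
\]
Between the two fronts, $g$ solves the heat equation, and on both fronts it is nonpositive. We will use this to compare the integrals of $g$ and $G$ behind the front $\Lambda$. Optional stopping then leaves no room for a gap between the fronts.

\medskip
\noindent\emph{Step 1: Three properties of $g$.}

(a) \emph{For $t>0$, we have $g(t,\Lambda_t)\le0$, and $g(t,x)\le\alpha(x-\ell_t)/\sqrt t$ for $x\ge\ell_t$.}
The first bound holds because $W_{\sigma\wedge t}\le\Lambda_t$ implies $\tau\le t$. For the second, note that $g(t,x)\le\ell_t-x+\alpha\P(\ell_t<W_t\le x)$ and that $W_t$ has a density bounded by $1/\sqrt t$.

(b) \emph{On the open set $\{t>0,\ x>\ell_t\}$, the function $g$ is smooth and $\partial_tg=\frac12\partial_{xx}g$. For each $\delta>0$, $\partial_tg$ is bounded on $\{t\ge\delta,\ x\ge\ell_t+\delta\}$.}
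Let $\psi(r,z)=\P(B_r>z)$ for $r>0$, and $\psi(r,z)=0$ for $r\le0$. For $x>\ell_t$, the strong Markov property gives
\begin{align*}
\P(W_{\sigma\wedge t}>x)&=\P(W_t>x)-\P(\sigma\le t,\ W_t>x)\\
&=\E[\psi(t,x-X_{0-})]-\E[\psi(t-\sigma,x-W_\sigma);\ \sigma<\infty].
\end{align*}
On $\{r\ge\delta\}\cup\{z\ge\delta\}$, the function $\psi$ is a smooth solution of the heat equation with bounded derivatives. Since $W_\sigma\le\ell_t$ on $\{\sigma\le t\}$ and $\ell$ is right-continuous, we may differentiate under the expectations.

(c) \emph{For all but countably many $x$, the function $g(\cdot,x)$ is continuous on $[0,\infty)$ and constant on $\{t:\ell_t\ge x\}$.}
Exclude the atoms of $X_{0-}$ and those of $W_\sigma$ on $\{\sigma<\infty\}$. Then $\P(W_{\sigma\wedge t}=x)=0$ for all $t$, which gives continuity. If $\ell_t\ge x$ and $\sigma>t$, then $W_{\sigma\wedge r}\ge x$ for all $r\ge t$. Hence $\P(W_{\sigma\wedge r}<x)$ does not depend on $r\ge t$.

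\medskip
\noindent\emph{Step 2: Integration by parts between the fronts.}
Fix a continuity point $T>0$ of $\Lambda$, and let $0<\eps<T$. Choose a smooth convex function $\beta$ with $(y-2\eps)^+\le\beta(y)\le(y-\eps)^+$. We integrate $\partial_t\beta(g)$ over
\[
R=\{(t,x):\eps<t<T,\ \ell_t<x<\Lambda_t\}
\]
in two ways. By (a), $\beta'(g)$ vanishes on $R$ unless $x-\ell_t\ge\eps^{3/2}/\alpha$. So the integrand is bounded by (b), and Fubini's theorem applies.

For fixed $t$, (a) shows that there are no boundary terms in
\[
\int_{\ell_t}^{\Lambda_t}\partial_t\beta(g)\,dx
=\frac12\int_{\ell_t}^{\Lambda_t}\beta'(g)\,\partial_{xx}g\,dx
=-\frac12\int_{\ell_t}^{\Lambda_t}\beta''(g)(\partial_xg)^2\,dx\le0 .
\]
For fixed $x\in(0,\Lambda_T)$, the section of $R$ is, up to an endpoint, the part of $(s(x)\vee\eps,T)$ where $\ell_t<x$. By (c), for almost every $x$ the integral over it equals $\beta(g(T,x))-\beta(g(s(x)\vee\eps,x))$. Integrating in $x$ and letting $\eps\to0$, we obtain by bounded convergence
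\[
\int_0^{\Lambda_T}g(T,x)^+\,dx\le\int_0^{\Lambda_T}g(s(x),x)^+\,dx .
\]
Since $\sigma\ge\tau$, the event $\{W_{\sigma\wedge s(x)}\le x\}$ is contained in the left-hand side of \eqref{eq:inclusion}. Therefore $g(s(x),x)\le G(T,x)$. Moreover, $G(T,x)\ge0$ by \eqref{eq:key}. Hence
\begin{equation}\label{eq:kato}
\int_0^{\Lambda_T}(g-G)(T,x)\,dx\le0 .
\end{equation}

\medskip
\noindent\emph{Step 3: Optional stopping.}
We have
\[
\int_\R(g-G)(T,x)\,dx=\alpha\E[B_{\tau\wedge T}-B_{\sigma\wedge T}]=0 .
\]
For $x<0$, both $g(T,x)$ and $G(T,x)$ equal $\alpha\P(X_{0-}\le x)-x$. For $x\ge\Lambda_T$, we have $(g-G)(T,x)=-\alpha\P(\tau\le T<\sigma,\ W_T>x)$. Together with \eqref{eq:kato}, this forces
\begin{equation}\label{eq:null}
\P(\tau\le T<\sigma,\ W_T>\Lambda_T)=0 .
\end{equation}

Suppose now that $\ell_t<\Lambda_t$ for some $t$, that is, $\P(\tau\le t<\sigma)>0$. Then $A=\{\tau\le t<\sigma,\ W_t>\ell_t+2\delta\}$ has positive probability for some $\delta>0$. Choose a continuity point $T>t$ of $\Lambda$ with $\ell_T<\ell_t+\delta$. Independently of $A$, with positive probability $B-B_t$ stays above $-\delta$ on $[t,T]$ and ends above $\alpha$. When both events occur, $\tau\le T<\sigma$ and $W_T>\alpha\ge\Lambda_T$. This contradicts \eqref{eq:null}.
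\end{proof}

We can now prove the main theorem. The choice \eqref{eq:perturbed} satisfies its hypothesis, so it contains \cite[Theorem 3.12]{CRR}.

\begin{theorem}\label{thm:donsker}
Suppose that $X^h_{0-}\to X_{0-}$ in law as $h\to0$. Then $\lim_{h\to0}\Lmin^h_t=\Lmin_t$ at every continuity point $t$ of $\Lmin$.
\end{theorem}

\begin{proof}
By Helly's theorem, it suffices to show that $\Lambda=\Lmin$ whenever $h_n\to0$ and $\Lmin^{h_n}\to\Lambda$ in $M$. By Donsker's theorem, $W^{h_n}\to W$ in law. Solutions depend only on the law of the driving process, and $W$ is continuous. By Skorokhod's representation theorem, we may therefore assume that $W^{h_n}\to W$ locally uniformly, almost surely.

Lemma \ref{lem:limit} shows that $\Lambda$ is a solution and that $\tau^n:=\tau(W^{h_n},\Lmin^{h_n})\to\tau:=\tau(W,\Lambda)$. Hence $W^{h_n}_{\tau^n\wedge t}\to W_{\tau\wedge t}$ almost surely. Let $t$ be a continuity point of $\Lambda$ and let $x<\Lambda_t$. Then $x<\Lmin^{h_n}_t$ for large $n$. Since $(-\infty,x]$ is closed, Lemma \ref{lem:discrete} gives
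\[
\alpha\P(W_{\tau\wedge t}\le x)\ge\limsup_{n\to\infty}\alpha\P\big(W^{h_n}_{\tau^n\wedge t}\le x\big)\ge x .
\]
By Proposition \ref{prop:unique}, $\Lambda=\Lmin$.
\end{proof}

\subsection{Physical solutions and a rate of convergence}

For $X_{0-}\ge0$, a solution of \eqref{eq:mv} is physical if
\begin{equation}\label{eq:physical}
\Lambda_t-\Lambda_{t-}=\inf\{y>0:\alpha\P(\tau\ge t,\ W_t\le\Lambda_{t-}+y)<y\},\qquad t\ge0 .
\end{equation}

\begin{corollary}
For every initial law on $[0,\infty)$, each physical solution equals $\Lmin$.
\end{corollary}

\begin{proof}
Let $0\le x<\Lambda_t$ and $s=s(x)$, so that $\Lambda_{s-}\le x\le\Lambda_s$. By \eqref{eq:inclusion},
\[
\alpha\P(W_{\tau\wedge t}\le x)\ge\Lambda_{s-}+\alpha\P(\tau\ge s,\ W_s\le x).
\]
The right-hand side is at least $x$. This is trivial for $x=\Lambda_{s-}$, follows from \eqref{eq:mv} for $x=\Lambda_s$, and follows from \eqref{eq:physical} in between. So Proposition \ref{prop:unique} applies.
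\end{proof}

For completeness, we also recover the rate in \cite[Theorem 3.13]{CRR}. The contraction argument is the one used there, and it does require strong approximation. Assume that $\E[e^{\theta Y_1}]<\infty$ for all $\theta$ near $0$. By \cite[Theorem 1]{KMT}, there are constants $a,b,c>0$ and a coupling with a Brownian motion $B$ such that
\[
\P\Big(\max_{m\le n}\Big|\sum_{k=1}^mY_k-B_m\Big|>a\log n+z\Big)\le be^{-cz},\qquad n\ge1,\ z>0 .
\]
The largest oscillation of $B$ over $n$ unit intervals has mean $O(\sqrt{\log n})$. Integrating the tail bound and rescaling, we obtain for each $T>0$ and $h\le1/2$ a coupling, independent of $X_{0-}$, with
\[
e_h:=\E\sup_{t\le T}|B^h_t-B_t|\le C\sqrt h\log(1/h).
\]
Here $C$ depends only on $T$ and the law of $Y_1$.

\begin{theorem}
Assume in addition that $X_{0-}$ has a density bounded by $K$, where $\alpha K<1$. Let $X^h_{0-}$ be a function of $X_{0-}$ with $|X^h_{0-}-X_{0-}|\le\delta_h$. Then
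\[
\sup_{t\le T}|\Lmin^h_t-\Lmin_t|\le\frac{\alpha K}{1-\alpha K}\,(\delta_h+e_h).
\]
For the choice \eqref{eq:perturbed}, the error is thus $O(\sqrt h\log(h)^2)$.
\end{theorem}

\begin{proof}
Let $d$ denote the left-hand side. We have
\[
\Lmin_t=\alpha\P\Big(X_{0-}\le\max_{r\le t}(\Lmin_r-B_r)\Big),\qquad
\Lmin^h_t=\alpha\P\Big(X^h_{0-}\le\max_{r\le t}(\Lmin^h_r-B^h_r)\Big).
\]
Condition on $(B,B^h)$. Since the distribution function of $X_{0-}$ is $K$-Lipschitz, we get $d\le\alpha K(d+\delta_h+e_h)$.
\end{proof}

\begin{remark}
If one is willing to quote \cite{KMT}, the case of Theorem \ref{thm:donsker} treated in \cite{CRR} has a shortcut that bypasses Lemma \ref{lem:discrete} and Proposition \ref{prop:unique}. It is a direct form of the shift idea of \cite{CRS,CRR}. Let the density be bounded by any $K$. For small $h$, \eqref{eq:perturbed} gives $X^h_{0-}\ge X_{0-}+\alpha Ke_h$. Let $\ell$ equal $\min(\alpha,\Lmin+\alpha Ke_h)$ on $[0,T)$ and $\alpha$ afterwards. For $t<T$,
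\[
\Gamma_{W^h}[\ell]_t\le\alpha\P\Big(X_{0-}\le\sup_{r\le t}(\Lmin_r-B^h_r)\Big)\le\Lmin_t+\alpha Ke_h .
\]
Thus $\ell$ is a supersolution, and $\Lmin^h\le\Lmin+\alpha Ke_h$ on $[0,T)$. Every limit point is a solution by Lemma \ref{lem:limit} and lies below $\Lmin$, so it equals $\Lmin$. This route leaves the main difficulty inside the strong approximation theorem, and it needs all three extra hypotheses.
\end{remark}

\end{document}
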